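\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\Mon{{\rm Mon}}
\def\EU{{\rm EU}}
\def\Vol{{\rm Vol}}
\def\la{\langle}
\def\ra{\rangle}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{assumption}[subsection]{Assumption}
\newenvironment{proof}{\par\medskip\noindent{\bf Proof}}{\hfill$\Box$\par\medskip}

\title{The monodromy group of A-hypergeometric functions with a wide Newton polytope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The monodromy representations of the non-resonant A-hypergeometric systems with a given
set $A$ are specializations of one representation on a Hermitian lattice over a ring of
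Laurent polynomials. Suppose that the convex hull of $A$ has large lattice width, and that
$A$ is simplicial or has an interior point. We prove that the monodromy transformations
around the discriminant are exactly all root reflections of this lattice. For simplicial
$A$ this determines the full monodromy group for all non-resonant parameters at once. Its
commutator subgroup is the elementary unitary group, and it has Kazhdan's property (T).
\end{abstract}

\parindent=0pt
\parskip=4pt

\section{Introduction}
The A-hypergeometric systems of Gel'fand, Kapranov and Zelevinsky \cite{GKZ1} contain the
classical hypergeometric equations in one and several variables as special cases. We begin
by fixing notation. Let $n\ge2$ and let $A\subset\Z^n$ be a finite set whose differences span
$\Z^n$. Let $P$ be its convex hull and $D=\Vol(A)$ the volume of $P$, normalized so that a
unimodular simplex has volume $1$. For $\alpha=(\alpha_0,\ldots,\alpha_n)\in\C^{n+1}$ the system
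$H_A(\alpha)$ in the variables $v_a$, $a\in A$, consists of the equations
$$\sum_av_a\partial_a\Phi=\alpha_0\Phi,\qquad \sum_aa_kv_a\partial_a\Phi=\alpha_k\Phi,\qquad
\prod_{l_a>0}\partial_a^{l_a}\Phi=\prod_{l_a<0}\partial_a^{-l_a}\Phi,$$
where $k=1,\ldots,n$ and $l\in\Z^A$ satisfies $\sum l_a=0$ and $\sum l_aa=0$. The system is
{\it non-resonant} if $\alpha+\Z^{n+1}$ misses the complex span of every facet of the cone over
$\{1\}\times P$. We use the following facts from \cite{GKZ2}, \cite{Ad}, \cite{Be1}, \cite{SW}.

\begin{theorem}\label{known}
A non-resonant system $H_A(\alpha)$ has rank $D$. Its monodromy representation is irreducible
and depends only on $\alpha$ modulo $\Z^{n+1}$.
\end{theorem}

Little is known about which groups occur as monodromy groups. In one variable Levelt gave
generators, and Beukers and Heckman \cite{BH} found the Zariski closure. For systems with a
basis of Mellin-Barnes integrals, Beukers \cite{Be2} computed matrices for the subgroup
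generated by the local monodromy groups. Forsg{\aa}rd and Matusevich \cite{FM} showed that one
can often add points to $A$ without changing the monodromy, and \v{S}penko and Van den Bergh
\cite{SVdB} described the representation in the quasi-symmetric case. In \cite{Be2} Beukers
also conjectured a description of an invariant Hermitian form for real $\alpha$. This was
taken up by Verschoor \cite{Vs} and by Goto and Matsubara-Heo \cite{GM}.

A list of generators does not tell us which matrices belong to the group, and already for
rational $\alpha$ that question is delicate. Some hypergeometric groups are arithmetic, by
work of Singh and Venkataramana \cite{SV}, \cite{Ve1}, \cite{Ve2}. Others have infinite index
in the integral points of their Zariski closure, see \cite{DM}, \cite{BT}, \cite{FMS}. An exact
answer is known in a related situation, the monodromy of singularities and of projective
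hypersurfaces with integer coefficients. There Janssen \cite{Ja}, Ebeling \cite{Eb} and
Beauville \cite{Bea} showed that, apart from small cases, every vector which satisfies the
obvious numerical conditions is a vanishing cycle.

In this paper we prove an exact result of that kind for A-hypergeometric systems, valid for all
non-resonant complex parameters simultaneously. Let $T=(\C^*)^n$ and identify $v\in\C^A$ with
$f=\sum v_ax^a$. Let $Y_A\subset\C^A$ be the complement of the principal A-determinant. For
$f\in Y_A$ let $\widetilde U$ be the covering of $U=\{x\in T\mid f(x)\ne0\}$ on which
$\log x_1,\ldots,\log x_n$ and $\log f$ are single valued. Denote by $t_1,\ldots,t_n,q$ the deck
transformations which add $2\pi i$ to one of these logarithms. Then
$$M=H_n(\widetilde U,\Z)\quad\mbox{is a module over}\quad
R=\Z[t_1^{\pm1},\ldots,t_n^{\pm1},q^{\pm1}].$$
Let $\Mon$ be the image of $\pi_1(Y_A)$ in ${\rm Aut}_R(M)$. As in \cite{Be2}, a {\it local
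monodromy group} is the image of the loops in a torus $\{|v_a|={\rm const}\}\subset Y_A$.

The ring $R$ has the involution $b\mapsto\bar b$ which inverts the variables. Put
$\lambda=(-1)^{n-1}q$. A {\it $\lambda$-Hermitian form} on $M$ is an $R$-valued form which is
linear in the first argument and satisfies $\la m',m\ra=\lambda\overline{\la m,m'\ra}$. A vector
$w$ is {\it unimodular} if $\la M,w\ra=R$. A {\it root} is a unimodular vector $\delta$ with
$\la\delta,\delta\ra=1+\lambda$. It defines the unitary reflection
$$r_\delta(m)=m-\la m,\delta\ra\delta.$$
Let $W(M)$ be the group generated by the reflections in all roots. If $\la e,e\ra=\la w,e\ra=0$
and $c+\lambda\bar c=\la w,w\ra$, then the {\it Eichler transformation}
\begin{equation}\label{eichler}
E(e,w,c):\ m\mapsto m+\la m,e\ra w-\bar\lambda\big(\la m,w\ra+c\la m,e\ra\big)e
\end{equation}
is a unipotent isometry. Those with $e$ unimodular generate the {\it elementary unitary group}
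$\EU(M)$. Both groups are defined in terms of the form alone, and both are normal in the
unitary group of $M$.

We call $P$ {\it wide} if it contains the points $b\pm6u_1,\ldots,b\pm6u_n$ for some $b\in\Z^n$
and some basis $u_1,\ldots,u_n$ of $\Z^n$. By \cite{AHN} this holds as soon as the lattice width of
$P$ exceeds a constant depending on $n$. We call $A$ {\it simplicial} if each facet of $P$
contains exactly $n$ points of $A$, as is the case for points in general position.

\begin{assumption}\label{assume}
The polytope $P$ is wide, and $A$ is simplicial or contains an interior point of $P$.
\end{assumption}

The points $b\pm6u_k$ need not belong to $A$. So the number of essential variables
$|A|-n-1$ is arbitrary, and it may be one.

\begin{theorem}\label{main}
Under Assumption \ref{assume} the module $M$ is free of rank $D$. It carries a $\Mon$-invariant
$\lambda$-Hermitian form, depending only on $P$, and the following statements hold.
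\begin{enumerate}
\item The monodromy transformations around the A-discriminant are exactly the reflections
$r_\delta$, where $\delta$ runs through all roots of $M$. In particular $W(M)$ is a normal subgroup
of $\Mon$.
\item The roots form one orbit under $\EU(M)$, and $W(M)=\EU(M)\rtimes\la r_\delta\ra$ for any
root $\delta$.
\item If $A$ is simplicial, then $\Mon$ is generated by $W(M)$ and any one local monodromy group,
and
$$[\Mon,\Mon]=\EU(M).$$
\item For every non-resonant $\alpha\in\C^{n+1}$, the monodromy representation of $H_A(\alpha)$ is
obtained from $M$ by the substitution $q=e^{2\pi i\alpha_0}$, $t_k=e^{-2\pi i\alpha_k}$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Suppose that Assumption \ref{assume} holds. Then $\EU(M)$ has Kazhdan's property (T). If $A$ is
simplicial, the same therefore holds for the commutator subgroup of the monodromy group of every
non-resonant $H_A(\alpha)$. For rational non-resonant $\alpha$ the monodromy group is arithmetic,
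whether or not $A$ is simplicial.
\end{corollary}

The theorem has two limitations.
\begin{enumerate}
\item Some condition on $P$ is necessary. For Lauricella's $F_D$ the invariant form is definite
on an open set of real parameters \cite{DM}, so the generic monodromy group has no non-trivial
unipotent element. We do not claim that the number $6$ is optimal, or that the condition on
$A$ is needed.
\item For non-simplicial $A$ the group $\Mon/W(M)$ is a quotient of the fundamental group of the
complement of the discriminants of the proper faces. We do not determine this quotient.
\end{enumerate}

Sections \ref{loops} and \ref{twisted} set up Picard-Lefschetz theory over $R$. In Section
\ref{cubes} we find vanishing cycles indexed by the cells of the cubical grid in $\R^n$, and in
Section \ref{planes} the boundary of a single square yields Eichler transformations. The idea of
passing from reflections to Eichler transformations is that of \cite{Eb} and \cite{Ja}. Their
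arguments use the arithmetic of $\Z$, whereas $R$ has dimension $n+2$. We replace them by
Proposition \ref{spread}, which holds over any commutative ring. From now on Assumption
\ref{assume} is in force. After a change of coordinates, which does not affect $q$, we may take
$b=0$ and $u_1,\ldots,u_n$ the standard basis.

\section{Loops around the discriminant}\label{loops}
Let $\hat A=P\cap\Z^n$ and $A\subset A'\subset\hat A$. We recall some facts on the principal
determinant $E_{A'}$ from \cite[Chapter 10]{GKZ3}. It vanishes at $f$ if and only if the
restriction of $f$ to some face of $P$, possibly $P$ itself, has a singular zero in $T$. Thus
$Y_{A'}=Y\cap\C^{A'}$, where $Y=Y_{\hat A}$. The polynomial $E_{A'}$ is a product of powers of the
discriminants of the faces. The irreducible discriminant $\Delta_{A'}$ of $P$ itself occurs to the
first power. If $A'$ is simplicial, the other factors are the coefficients of the vertices.
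Finally, the Newton polytope of $E_{A'}$ is the secondary polytope. Hence the lowest and highest
exponents of $v_a$ in $E_{A'}$ are $D-\Vol(A'\setminus a)$ and $D$.

The spaces $U$ form a locally trivial family over $Y$, see \cite{Kh}, so $\pi_1(Y)$ acts on $M$. A
{\it meridian} of a hypersurface is a loop which runs to a general point of it, circles it once
positively and returns. The meridians of an irreducible hypersurface are all conjugate. Let
$\Gamma\subset{\rm Aut}_R(M)$ be the group generated by the meridians of $\Delta_{\hat A}$ in $Y$.

Call a line in $\C^{A'}$ in the direction of $v_a$ {\it full} if it meets $E_{A'}=0$ in as many
distinct points as a general line in that direction does. The full lines, with these points
removed, are the fibres of a fibre bundle whose total space is Zariski open in $Y_{A'}$. The
fundamental group of this open set surjects onto $\pi_1(Y_{A'})$. So the loops in one full line
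generate a normal subgroup of $\pi_1(Y_{A'})$. Moreover, conjugation by any element of
$\pi_1(Y_{A'})$ takes a loop around a puncture of the line to another such loop in the line.

The next lemma is proved by the method of \cite{FM}.

\begin{lemma}\label{sparse}
We have $\Gamma\subset\Mon$. The discriminant $\Delta_A$ is not constant, and its meridians in $Y_A$
are meridians of $\Delta_{\hat A}$ in $Y$.
\end{lemma}

\begin{proof}: Suppose first that $a\in A$ is interior to $P$. The only factor of $E_{A'}$ which
involves $v_a$ is $\Delta_{A'}$, and it has degree $D$ in $v_a$. This holds both for $A'=A$ and for
$A'=\hat A$. A general line in $\C^A$ in the direction of $v_a$ therefore has $D$ distinct punctures,
and it is full in $\C^{\hat A}$. The loops around the punctures are meridians of both
discriminants, and their monodromies generate $\Gamma$.

Now let $A$ be simplicial without interior points. Then $A$ consists of vertices, and $|A|\ge n+2$
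since a unimodular simplex is not wide. By Carath\'eodory's theorem there is an $a\in A$ such that
$0$ lies in the convex hull of $A\setminus a$. The set $A'=A\cup\{0\}$ is simplicial as well. A general
line in the direction of $v_a$ has $\Vol(A\setminus a)+1\ge2$ punctures, both in $\C^A$ and in
$\C^{A'}$. One of them is $v_a=0$ and the others lie on the discriminant. So a general such line in
$\C^A$ is full in $\C^{A'}$. It follows that meridians of $\Delta_A$ are meridians of $\Delta_{A'}$, and
that every meridian of $\Delta_{A'}$ lies in the image of $\pi_1(Y_A)$. Now apply the first case to $A'$.
\end{proof}

\section{Twisted vanishing cycles}\label{twisted}
Let $f\in Y$ be such that the line $\{f-\tau\mid\tau\in\C\}$ is full. Then $f:T\to\C$ has $D$ distinct
critical values $\tau_1,\ldots,\tau_D$. By Kouchnirenko's theorem \cite{Ko} there is just one critical
point over each, and it is non-degenerate. Since $0$ is interior to $P$, all fibres are transversal
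to the boundary of a smooth toric compactification, so $f$ is a trivial fibration near infinity.
Choose a regular value $\tau_0$, put $X=f^{-1}(\tau_0)$ and take $f-\tau_0$ as base point of $Y$.
Then $U=T\setminus X$.

Choose disjoint paths $\gamma_i$ from $\tau_0$ to $\tau_i$ which leave $\tau_0$ at angles
$0<\theta_1<\cdots<\theta_D<2\pi$. Let $\widetilde X$ be the inverse image of $X$ in the universal
covering $\widetilde T$ of $T$. Then $H_n(\widetilde T,\widetilde X)$ is free over
$\Lambda=\Z[t_1^{\pm1},\ldots,t_n^{\pm1}]$, and a basis is given by lifts $L_i$ of the Lefschetz thimbles
over the $\gamma_i$. Put $\varepsilon=(-1)^{n-1}$. By the Picard-Lefschetz formula \cite{AGV}, the loop
which follows $\gamma_i$ and circles $\tau_i$ counterclockwise acts by
$$h_i(L)=L-(L,L_i)L_i,\qquad (L,L')=\pm\sum_{u\in\Z^n}(\partial L\cdot t^u\partial L')\,t^u.$$
The sign depends only on $n$. We have $(L',L)=\varepsilon\overline{(L,L')}$ and $(L_i,L_i)=1+\varepsilon$.
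The {\it Seifert form} is the sesquilinear form $S$ whose matrix $S_{ij}=S(L_i,L_j)$ is upper
triangular with $S_{ii}=1$ and $S_{ij}=(L_i,L_j)$ for $i<j$. Thus
$(L,L')=S(L,L')+\varepsilon\overline{S(L',L)}$.

The following is Givental's twisted Picard-Lefschetz formula \cite{Gi}, with coefficients in
$\Lambda$.

\begin{proposition}\label{PL}
The $R$-module $M$ has a basis $\delta_1,\ldots,\delta_D$ such that the loop around $\tau_i$ acts by
$r_{\delta_i}$ for the $\lambda$-Hermitian form
\begin{equation}\label{form}
\la\delta_i,\delta_j\ra=S_{ij}+\lambda\overline{S_{ji}}.
\end{equation}
\end{proposition}

\begin{proof}: Let $V\subset U$ be the inverse image of a small punctured disc around $\tau_0$, and
$\widetilde V$ its inverse image in $\widetilde U$. Up to homotopy, $U$ is obtained from $V$ by attaching
the thimbles. So $H_n(\widetilde U,\widetilde V)$ is free over $R$ with basis $\ell_1,\ldots,\ell_D$, where
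$\ell_i$ is the lift of $L_i$ on which $\arg(f-\tau_0)$ tends to $\theta_i$ near $X$. The space
$\widetilde V$ is homotopy equivalent to $\widetilde X$, and $q$ acts trivially on its homology. As
$\widetilde X$ is Stein of dimension $n-1$, we get an exact sequence
$$0\to M\to H_n(\widetilde U,\widetilde V)\to H_{n-1}(\widetilde X).$$
The last map puts $q=1$ and sends $\ell_i$ to $\partial L_i$. The $\partial L_i$ are independent over
$\Lambda$ because $\widetilde T$ is contractible. Hence the $\delta_i=(1-q)\ell_i$ form a basis of $M$, and
it suffices to compute the monodromy of the $\ell_j$.

Fix $j$. Cut the plane along a path from $\tau_0$ to $\infty$ which misses the $\gamma_k$ and leaves
$\tau_0$ at an angle just below $\theta_j$. On the cut plane take the branch of $\log(f-\tau_0)$ used for
$\ell_j$. It defines a $\Lambda$-linear map $H_n(\widetilde T,\widetilde X)\to H_n(\widetilde U,\widetilde V)$
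which sends $L_i$ to $\ell_i$ for $i\ge j$ and to $q\ell_i$ for $i<j$. For $i\ne j$ the motion of $\tau_0$
around $\tau_i$ drags $\gamma_j$ to a path which avoids the cut, and it does not change the branch at
$\tau_j$. So $\ell_j$ goes to the image of $h_i(L_j)$. This is $\ell_j-S_{ji}\ell_i$ if $i>j$, and
$\ell_j-\varepsilon q\overline{S_{ij}}\ell_i$ if $i<j$. For $i=j$ the path makes one full turn, so $\ell_j$ is
multiplied by $-\varepsilon q=-\lambda$. In all cases this agrees with $r_{\delta_i}$.
\end{proof}

The $r_{\delta_i}$ generate $\Gamma$. By a {\it vanishing cycle} we mean a vector $u\gamma\delta_i$ with
$\gamma\in\Gamma$ and $u$ a unit of $R$. The units are the monomials with coefficient $\pm1$, so
$u\bar u=1$ and $r_{u\delta}=r_\delta$. Thus $r_\delta\in\Gamma$ for every vanishing cycle $\delta$.

\begin{proposition}\label{orbit}
Up to units the vanishing cycles form one $\Gamma$-orbit. The monodromies of the meridians of
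$\Delta_{\hat A}$ are the reflections in the vanishing cycles. The form (\ref{form}) is invariant under
$\pi_1(Y)$.
\end{proposition}

\begin{proof}: Let $Z$ be the affine space of polynomials in $\C^{\hat A}$ which agree with $f$ on
$\partial P$. The monomials $1,x_1,\ldots,x_n$ are interior. So the pairs consisting of an element of
$Z$ and a singular zero of it form an affine bundle over $T$, and $Z\setminus Y$ is irreducible. The
map which forgets the constant term is smooth from $Z\cap Y$ onto an affine space, with connected
fibres. By \cite[Lemma 1.5]{No} the loops in our full line generate $\pi_1(Z\cap Y)$. Hence the
$r_{\delta_i}$ are conjugate in $\Gamma$. By Section \ref{loops}, so are the monodromies of all meridians.

Therefore, for $g\in\pi_1(Y)$ and any $i$, we have $gr_{\delta_i}g^{-1}=r_\delta$ with $\delta\in\Gamma\delta_1$.
The vectors $g\delta_i$ and $\delta$ are proportional and each belongs to a basis, so they differ by a
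unit. Taking $g=1$ gives the first claim. In general we get $gr_{\delta_i}g^{-1}=r_{g\delta_i}$, which says
that $\la g^{-1}m,\delta_i\ra=\la m,g\delta_i\ra$ for all $m$. So $g$ is an isometry.
\end{proof}

The form can be read off from the monodromies of the meridians, so it does not depend on our
choices. We now prove part 4 of Theorem \ref{main}. It is a version of the theorem on Euler
integrals in \cite{GKZ2}.

\begin{proposition}\label{euler}
Let $\alpha$ be non-resonant. Make $\C$ an $R$-algebra by $q=e^{2\pi i\alpha_0}$ and
$t_k=e^{-2\pi i\alpha_k}$. Then $M\otimes_R\C$ is the monodromy representation of $H_A(\alpha)$.
\end{proposition}

\begin{proof}: By Theorem \ref{known} we may assume ${\rm Re}\,\alpha_0>0$. For $f\in Y_A$ and a cycle
$m\in M$ put
$$\Phi_m(f)=\frac1{1-e^{2\pi i\alpha_0}}\int_mf^{\alpha_0}x_1^{-\alpha_1}\cdots x_n^{-\alpha_n}\,
\frac{dx_1}{x_1}\wedge\cdots\wedge\frac{dx_n}{x_n}.$$
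When $\alpha_0$ is a positive integer the integrand is holomorphic on $\widetilde T$ and the integral
vanishes. So $\Phi_m$ is holomorphic in $\alpha$ for ${\rm Re}\,\alpha_0>0$. It satisfies $H_A(\alpha)$, and
$m\mapsto\Phi_m$ is an equivariant map from $M\otimes\C$ to the solution space. A general point of
$\Delta_A=0$ is a polynomial with an ordinary double point. Near it, $\Phi_\delta$ for the corresponding
vanishing cycle $\delta$ is the integral over a small thimble. This is asymptotic to a non-zero
constant times the $(\alpha_0+n/2)$-th power of the critical value. So our map is not zero. Its target
is irreducible and both sides have dimension $D$, hence it is an isomorphism.
\end{proof}

\section{A cubical system of vanishing cycles}\label{cubes}
By a {\it cell} we mean a closed face, of any dimension, of the tiling of $\R^n$ by unit cubes. We
write $[\sigma\subset\rho]$ for $1$ if the cell $\sigma$ is contained in the cell $\rho$, and for $0$ otherwise.

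\begin{proposition}\label{grid}
There are vanishing cycles $\delta_\sigma$, indexed by the cells, such that
$\delta_{\sigma+6u}=t^u\delta_\sigma$ and
$$\la\delta_\sigma,\delta_\rho\ra=\sum_{u\in\Z^n}\big([\sigma\subset\rho+6u]+\lambda[\rho+6u\subset\sigma]\big)t^u.$$
\end{proposition}

\begin{proof}: The exponents of $F=\sum_k(x_k^6+x_k^{-6})$ lie in $\hat A$. With $x_k=e^{2\pi i\xi_k/6}$
we have $F=\sum_k2\cos2\pi\xi_k$ on $\widetilde T=\C^n$, and $t^u$ is the translation by $6u$. The critical
points are the centres of the cells. They are non-degenerate, and the value at the centre of
$\sigma$ is $2n-4\dim\sigma$. The description of the $h_i$ and of $S$ in Section \ref{twisted} applies to
$F$, if we use the same path for critical points with the same value.

Take $\tau_0$ real and large. Let $L_\sigma$ be the thimble of $\sigma$ over a path in the lower half
plane, and $L_\sigma^+$ the thimble over a path in the upper half plane. The lower paths leave $\tau_0$
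in the order of increasing $\dim\sigma$. Number the lower thimbles modulo $6\Z^n$ in this order. The
upper path to a critical value is obtained by moving the lower one past all earlier ones. So, with
matching orientations,
$$L_j^+=h_1^{-1}\cdots h_{j-1}^{-1}L_j.$$
For $L$ in the span of $L_{i+1},L_{i+2},\ldots$ we have $h_i^{-1}L=L-\overline{S(L_i,L)}L_i$, and hence
$S(L_i,h_i^{-1}L)=0$. Adding multiples of $L_k$ with $k<i$ does not change this value. It follows that
\begin{equation}\label{dual}
S(L_j,L_j^+)=1,\qquad S(L_i,L_j^+)=0\quad(i\ne j).
\end{equation}

We compute the transition between the two bases by the method of Sebastiani and Thom. Let
$\tau_0$ go to $+\infty$ and regard thimbles as unbounded cycles along which ${\rm Re}\,F\to+\infty$.
Then $L_\sigma$ and $L_\sigma^+$ lie over rays of directions $e^{-i\eta}$ and $e^{i\eta}$, with $\eta>0$ small.

For the single function $2\cos2\pi\xi$ such cycles join the ends $k\pm i\infty$, $k\in\Z$. Both thimbles
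of the vertex $k$ run from $k-i\infty$ to $k+i\infty$. The two thimbles of the edge $[k,k+1]$ are the two
diagonals of the strip $k\le{\rm Re}\,\xi\le k+1$. With suitable translation invariant orientations,
$$L_{[k,k+1]}=L^+_{[k,k+1]}+L^+_k+L^+_{k+1},\qquad L_k=L_k^+.$$
A product of thimbles over parallel rays is the thimble of the sum of the functions over a ray
of the same direction. Multiplying out, we get $L_\rho=\sum_{\sigma\subset\rho}L_\sigma^+$ in $n$ variables.
Together with (\ref{dual}) this gives
$$S(L_\sigma,L_\rho)=\sum_u[\sigma\subset\rho+6u]\,t^u.$$

Return to a finite $\tau_0$. The thimbles $L_\sigma$ are then compact, and they are finite in number
modulo $6\Z^n$. So they survive a small perturbation of $F$ to a polynomial $f$ as in Section
\ref{twisted}, and the intersection numbers of their boundaries do not change. We can choose their
paths disjoint and away from the other critical values of $f$, and complete them to a system
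$\gamma_1,\ldots,\gamma_D$. Now apply (\ref{form}).
\end{proof}

\section{Eichler transformations}\label{planes}
We list some identities, each of which follows by substitution in (\ref{eichler}). Here $e$ and
$e'$ are isotropic and orthogonal to each other, $b\in R$, and the second argument of $E$ is always
orthogonal to the first. In (\ref{E5}) we assume $\la\delta,\delta\ra=1+\lambda$.
\begin{align}
E(e,w,c)E(e,w',c')&=E(e,w+w',c+c'+\la w',w\ra),\label{E1}\\
E(be,w,c)&=E(e,\bar bw,b\bar bc),\label{E2}\\
E(e,e',0)&=E(e',-\bar\lambda e,0),\label{E3}\\
E(e+e',w,c)&=E(e,w,c)\,E(e',w,c)\,E(e,-\bar\lambda ce',0),\label{E4}\\
r_{\delta-e}&=E(e,\delta,\lambda)\,r_\delta.\label{E5}
\end{align}
We also have $\gamma E(e,w,c)\gamma^{-1}=E(\gamma e,\gamma w,c)$ for every isometry $\gamma$, and adding a
multiple of $e$ to $w$ amounts to changing $c$. By (\ref{form}), for every $w\in M$ there is a $c$ with
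$c+\lambda\bar c=\la w,w\ra$.

For an isotropic vector $e$ define
$$K(e)=\{w\in e^\perp\mid E(e,w,c)\in\Gamma\mbox{ for some }c\}.$$
This is an additive group, and it is stable under every element of $\Gamma$ which fixes $e$.

\begin{proposition}\label{start}
Let $g=6^{n-1}$. There are mutually orthogonal planes $H_j=Re_j\oplus Re_{-j}$ in $M$,
$j=1,\ldots,g$, with $e_{\pm j}$ isotropic and $\la e_j,e_{-j}\ra=1$, such that
\begin{itemize}
\item[(a)] each $y_j=e_j+e_{-j}$ is a vanishing cycle,
\item[(b)] $E(e_j,be_k,0)\in\Gamma$ for all $b\in R$ and all $j,k\in\{\pm1,\ldots,\pm g\}$ with $|j|\ne|k|$,
\item[(c)] $E(e_j,0,c)\in\Gamma$ for all $j\in\{\pm1,\ldots,\pm g\}$ and all $c$ with $c+\lambda\bar c=0$.
\end{itemize}
\end{proposition}

\begin{proof}: We write $\sigma$ for $\delta_\sigma$. In the plane of the first two coordinates consider the
squares $Q=[0,1]\times[0,1]$ and $Q'=[1,2]\times[0,1]$. For cells in $Q\cup Q'$ Proposition \ref{grid}
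gives $\la\sigma,\rho\ra=[\sigma\subset\rho]+\lambda[\rho\subset\sigma]$. Let $p_i$, $i\in\Z/4$, be the vertices of
$Q$ and $s_i=[p_i,p_{i+1}]$ its edges, with $s_4=Q\cap Q'$. The vectors $d_i=r_{s_i}(p_i)=p_i-s_i$ are
vanishing cycles, and
$$\la d_i,d_i\ra=1+\lambda,\quad\la d_i,d_{i+1}\ra=-\lambda,\quad\la d_i,d_{i+2}\ra=0,\quad
\la d_i,d_{i-1}\ra=-1.$$
So $e=d_1+d_2+d_3+d_4$ is orthogonal to all $d_i$, and it is isotropic. The vectors
$r_{d_1}(d_2)=d_1+d_2$ and $r_{d_1+d_2}(d_3)=e-d_4$ are vanishing cycles too. By (\ref{E5}) we conclude
that $d_4\in K(e)$.

Let $\delta,\delta'$ be vanishing cycles orthogonal to $e$, with $\delta\in K(e)$. Applying $r_{\delta'}$ to
$\delta$ shows that $\la\delta,\delta'\ra\delta'\in K(e)$. Moreover $r_{\delta'}$ multiplies $\delta'$ by $-\lambda$. So if
$\la\delta,\delta'\ra$ equals $\pm1$ or $\pm\lambda$, then $\Z[q^{\pm1}]\delta'\subset K(e)$. We use this rule repeatedly.

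Let $s'$ be the edge of $Q'$ at $p_4$ other than $s_4$, and let $s''$ be the edge of $Q'$ opposite to
$s_4$. Then $\la e,s'\ra=\la e,Q'\ra=1$. So the vanishing cycle $d=r_{Q'}(s')=s'-Q'$ is orthogonal to
$e$. We have $\la d_4,d\ra=1$ and $\la d,s''\ra=-\lambda$, hence $d$ and $s''$ lie in $K(e)$. The cells which
are disjoint from $Q+6\Z^n$ are orthogonal to $e$. They include $s''$, and they form a connected
complex because $n\ge2$. If one cell properly contains another, their product is $1$ or $\lambda$. So all
these cells lie in $K(e)$. They are permuted by the $t^u$, and therefore $K(e)$ contains their span
over $R$.

Put $e_1=e$ and $e_{-1}=s'-e$. Then $e_{-1}$ is isotropic, $\la e_1,e_{-1}\ra=1$ and $y_1=s'$. Translate
the construction by the $g$ vectors in $\{0,3\}\times\{0,2,4\}\times\{0,\ldots,5\}^{n-2}$. The translates
of $Q\cup Q'$ are pairwise disjoint modulo $6\Z^n$. So we get orthogonal planes $H_j$ with
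$H_k\subset K(e_j)$ for positive $k\ne j$. The reflection $r_{y_j}$ fixes $H_k$ and sends $e_j$ to
$-e_{-j}$. Hence also $H_k\subset K(e_{-j})$.

By (\ref{E1}), commutators of these Eichler transformations give $E(e_{\pm j},0,b-\lambda\bar b)$ for
every $b\in R$. The involution $\mu\mapsto q/\mu$ fixes no monomial $\mu$, so every $c$ with
$c+\lambda\bar c=0$ has the form $b-\lambda\bar b$. This proves (c), and (b) follows.
\end{proof}

\section{Monodromy computation}\label{compute}
Put $H=H_1\oplus\cdots\oplus H_g$ and $M_1=H^\perp$, so that $M=H\oplus M_1$. We have no explicit
description of the vanishing cycles outside the cubical system. The next proposition shows that
none is needed.

\begin{proposition}\label{spread}
Let $R$ be any commutative ring with involution, let $\lambda\bar\lambda=1$, and let $M$ be a finitely
generated $R$-module with a $\lambda$-Hermitian form. Let $\Gamma$ be generated by the reflections in a
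$\Gamma$-stable set of vectors $\delta$ with $\la\delta,\delta\ra=1+\lambda$, which we call vanishing cycles.
Suppose there are $g\ge3$ planes $H_j$ as in Proposition \ref{start} which satisfy (a) and (b), and
suppose that $\Gamma y_1$ spans $M$. Then $K(e_j)$ and $K(e_{-j})$ contain $H_j^\perp$ for all $j$.
\end{proposition}

\begin{proof}: By (b) we only have to show that $M_1\subset K(e_{\pm j})$.

{\it Step} 1. {\it The group $I=K(e_j)\cap M_1$ is an $R$-module and is the same for all
$j\in\{\pm1,\ldots,\pm g\}$.} Let $w\in M_1$ and $E(e_j,w,c)\in\Gamma$. Let $|k|\ne|j|$ and $b\in R$. A
suitable $E(e_{-j},b'e_k,0)\in\Gamma$ fixes $w$ and sends $e_j$ to $e_j+be_k$. So
$E(e_j+be_k,w,c)\in\Gamma$. By (\ref{E4}) and (b) we get $E(be_k,w,c)\in\Gamma$, and by (\ref{E2}) this
means $\bar bw\in K(e_k)$. The claim follows. Put $M_0=H\oplus I$.

{\it Step} 2. {\it If $\delta$ is a vanishing cycle and $z=b_1e_1+b_2e_2$ is orthogonal to $\delta$, then}
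\begin{equation}\label{key}
\bar b_i\la e_3,\delta\ra\,\delta\in M_0\qquad(i=1,2).
\end{equation}
By (b) and (\ref{E1})--(\ref{E3}) we have $E(z,be_k,0)\in\Gamma$ for $|k|\ge3$ and all $b$. Let
$h\in H_1\oplus H_2$ be orthogonal to $z$. Some $E(e_{-3},h,c)$ lies in $\Gamma$. It fixes $z$ and sends
$e_3$ to $e_3+h-\bar\lambda ce_{-3}$, so $h\in K(z)$. Thus $H\cap z^\perp\subset K(z)$.

Put $a=\la e_3,\delta\ra$. The reflection $r_\delta$ fixes $z$ and sends $e_3$ to $e_3-a\delta$, so
$a\delta\in K(z)$. Write $\delta=h+w$ with $h\in H$ and $w\in M_1$. Then $h$ is orthogonal to $z$, so
$aw\in K(z)$, say $E(z,aw,c)\in\Gamma$. The transformation $E(e_{-i},e_3,0)$ fixes $w$ and sends $z$ to
$z+b_ie_3$. As in Step 1, formula (\ref{E4}) now gives $E(b_ie_3,aw,c)\in\Gamma$. Hence $\bar b_iaw\in I$,
which is (\ref{key}).

{\it Step} 3. {\it The proposition holds if $R$ is a finite product of fields.} In this case we can
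choose $z$ in Step 2 so that $b_1,b_2$ generate the unit ideal. So $\la e_3,\delta\ra\delta\in M_0$ for every
vanishing cycle $\delta$. Let $\gamma\in\Gamma$ act trivially on $M/M_0$. Applying the last statement to
$\gamma^{-1}\delta$, we get $\la\gamma e_3,\delta\ra\delta\in M_0$. For $\gamma$ we can take $1$, $r_{y_3}$ and
transformations $E(e_{-3},w,c)$ with any $w\in M_0\cap H_3^\perp$. The resulting vectors $\gamma e_3$ span
$M_0$. Hence $M_0$ is stable under every $r_\delta^{\pm1}$, and so under $\Gamma$. Since it contains $y_1$, it
equals $M$.

{\it Step} 4. {\it The general case.} Let $\mathfrak m$ be a maximal ideal,
$\mathfrak n=\mathfrak m\cap\overline{\mathfrak m}$ and $w\in M_1$. The hypotheses pass to $M/\mathfrak nM$, and
Step 3 applies to $R/\mathfrak n$. So some $\gamma\in\Gamma$ reduces to a transformation
$E(e_{-2},w+e_{-1}+e_{-3},c)$. The vanishing cycle $\delta=\gamma y_2$ satisfies
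$$\la e_1,\delta\ra\equiv\la e_3,\delta\ra\equiv1\pmod{\mathfrak n},\qquad\delta\in w+H+\mathfrak nM.$$
Apply (\ref{key}) with $z=\la e_1,\delta\ra e_2-\la e_2,\delta\ra e_1$ and $i=2$. Since
$\overline{\mathfrak n}=\mathfrak n$, the coefficient of $\delta$ in (\ref{key}) is $1$ modulo $\mathfrak n$. Hence
$w\in M_0+\mathfrak mM$. So $M=M_0+\mathfrak mM$ for every $\mathfrak m$, and $M=M_0$ by Nakayama's lemma.
\end{proof}

We return to our ring $R$. By Propositions \ref{orbit}, \ref{start} and \ref{spread}, the group $\Gamma$
contains every $E(e_j,w,c)$ with $j\in\{\pm1,\ldots,\pm g\}$. Let $G\subset\Gamma$ be the group which these
generate. The next statement is of a type familiar in Hermitian K-theory. We include the proof,
which follows Magurn, van der Kallen and Vaserstein \cite{MKV}.

\begin{proposition}\label{transitive}
The group $G$ acts transitively on the unimodular vectors $m$ with a given value of $\la m,m\ra$.
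\end{proposition}

\begin{proof}: The ring $R$ is Noetherian of dimension $n+2$, and $g=6^{n-1}\ge\dim R+2$. We use
prime avoidance in the following form. Let $J$ be an ideal, and suppose that $Rb+J$ lies in none of
finitely many primes. Then some element of $b+J$ lies in none of them.

This has the following consequence, for $R$ and for its quotients.
\begin{itemize}
\item[$(*)$] Given $a_1,\ldots,a_g$, we can add multiples of $a_1$ to $a_2,\ldots,a_g$ so that every prime
which contains $a_2,\ldots,a_g$ also contains $a_1$.
\end{itemize}
Indeed, for $j=2,\ldots,g$ in turn, move $a_j$ out of those minimal primes of $(a_2,\ldots,a_{j-1})$ which
do not contain $a_1$. A prime which violates $(*)$ would then have height at least $g-1>\dim R$. In
particular, elementary operations take any unimodular row of length $g$ to $(u,0,\ldots,0)$, for any
given unit $u$.

Put $a_j=\la e_j,m\ra$ and $b_j=\la e_{-j},m\ra$ for $j=1,\ldots,g$. We change $m$ repeatedly by elements
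of $G$.

First we arrange, for $j=1,\ldots,g$ in turn, that all primes containing $a_1,b_1,\ldots,a_j,b_j$ have
height at least $j$. Consider the minimal primes of $(a_1,b_1,\ldots,a_{j-1},b_{j-1})$ which contain
$a_j$. Since $m$ is unimodular, there is a $w\in(H_1\oplus\cdots\oplus H_j)^\perp$ such that
$b_j+\lambda\la w,m\ra$ lies in none of them. Applying $E(e_j,w,c)^{-1}$ to $m$ replaces $b_j$ by this
element modulo $a_j$, and it keeps $a_j$ and the earlier coordinates. At the end the $a_j$ and $b_j$
together generate $R$.

The transformations $E(e_j,be_k,0)$ perform arbitrary elementary operations on any row obtained by
choosing one of $a_j,b_j$ for each $j$. They act on the complementary row by elementary operations
as well. Let $\mathfrak a=(a_1,\ldots,a_g)$. Without changing $\mathfrak a$ we can therefore achieve
$(b_1,\ldots,b_g)\equiv(1,0,\ldots,0)$ modulo $\mathfrak a$. Now apply $(*)$ to $a_1,\ldots,a_g$. This changes $b_1$
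by multiples of $b_2,\ldots,b_g$, so we still have $b_1\equiv1$ modulo $\mathfrak a$. Hence the row
$(b_1,a_2,\ldots,a_g)$ is unimodular, and we can make $b_1=\lambda$.

Now $m=e_1+\beta e_{-1}+w$ with $w\in H_1^\perp$. After applying $E(e_{-1},-w,c)$ we may assume $w=0$.
Then $\la m,m\ra=\bar\beta+\lambda\beta$. If $\beta'$ gives the same value, then $E(e_{-1},0,\lambda(\beta-\beta'))$
is defined and sends $m$ to $e_1+\beta'e_{-1}$.
\end{proof}

\begin{proof} of Theorem \ref{main}. Freeness, the invariant form and part 4 were obtained in Section
\ref{twisted}. By Proposition \ref{transitive} every unimodular isotropic vector lies in $Ge_1$. Hence
$\EU(M)=G\subset\Gamma$. The vanishing cycle $y_1$ is a root, so by Proposition \ref{orbit} all vanishing
cycles are roots. Conversely, every root lies in $Gy_1$ and is therefore a vanishing cycle. Thus
$\Gamma=W(M)$, and part 1 follows from Lemma \ref{sparse}.

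The group $W(M)$ is generated by the $\EU(M)$-conjugates of one reflection $r_\delta$, so it equals
$\EU(M)\la r_\delta\ra$. The determinant is $1$ on $\EU(M)$, while $\det r_\delta=-\lambda$ has infinite order.
This proves part 2. It also shows that $\EU(M)$ is both the kernel of the determinant on $W(M)$ and
the commutator subgroup of $W(M)$.

Let $A$ be simplicial. Then $Y_A$ is the complement of $\Delta_A=0$ in the space where the
coefficients of the vertices do not vanish. So $\pi_1(Y_A)$ modulo the meridians of $\Delta_A$ is
abelian, and it is generated by the loops in any torus $\{|v_a|={\rm const}\}\subset Y_A$. This gives
the first statement of part 3. Moreover $[\Mon,\Mon]$ lies in $W(M)$ and has determinant $1$. So it
equals $\EU(M)$.
\end{proof}

\section{An example, one variable}\label{example}
Let $w_0,\ldots,w_n$ be positive integers without common factor. Let $A$ consist of $0$ and the
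images of the standard basis vectors in $\Z^{n+1}/\Z w\cong\Z^n$. Then $A$ is simplicial and
$D=\sum w_i$. The lattice width of $P$ is the least value of $\max k_i-\min k_i$ over the non-zero
integer relations $\sum k_iw_i=0$. So Theorem \ref{main} applies whenever the $w_i$ satisfy no short
relation.

Up to a monomial factor, the solutions of a generic $H_A(\alpha)$ are those of an ordinary
hypergeometric equation of order $D$. By Levelt's theorem \cite{BH}, its monodromy group
$\mathcal H$ is generated by the companion matrices of
$$\prod_{i=0}^n(x^{w_i}-a_i)\qquad\mbox{and}\qquad x^D-b,$$
where $a_i,b\in\C^*$ are exponentials of the parameters. This group differs from the monodromy group
of $H_A(\alpha)$ only by scalars, so the two have the same commutator subgroup. For algebraically
independent $a_i,b$ we conclude that $[\mathcal H,\mathcal H]\cong\EU(M)$. For any other non-zero values,
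$[\mathcal H,\mathcal H]$ is a quotient of this group.

For instance, take
$$A=\{(0,0),\ (-13,-6),\ (12,-6),\ (0,7)\}.$$
Its convex hull contains $(\pm6,0)$ and $(0,\pm6)$, and $w=(84,91,150)$. So the companion matrices of
$$(x^{84}-a_0)(x^{91}-a_1)(x^{150}-a_2)\qquad\mbox{and}\qquad x^{325}-b$$
generate a group whose commutator subgroup has property (T), for all $a_0,a_1,a_2,b\in\C^*$. Notice
that the fundamental group of the base is a free group of rank two.

\section{Hermitian forms and property (T)}
For real non-resonant $\alpha$ the involution of $R$ becomes complex conjugation, and
$\lambda^{-1/2}\la\ ,\ \ra$ becomes an invariant Hermitian form on the solution space. It is not zero,
since the planes $H_j$ survive specialization. By irreducibility it is non-degenerate and unique up
to a scalar, so it is the form considered in \cite{Be2}. It remains to prove Corollary \ref{cor}.

\subsection{Rational parameters}
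Let $\alpha$ be rational and non-resonant. Then $R$ specializes onto $\Z[\zeta]$ for a root of unity
$\zeta$. Let $k$ be the maximal real subfield of $\Q(\zeta)$. The isometries of determinant $1$ form an
absolutely almost simple group $\mathbf G$ over $k$. It is unitary if $\zeta\ne\pm1$, and orthogonal or
symplectic otherwise. Its $k$-rank is at least $g\ge6$. The monodromy group preserves
$M\otimes\Z[\zeta]$ and its determinants are roots of unity, so a subgroup of finite index lies in
$\mathbf G(O_k)$.

The $E(e_1,w,c)$ and the $E(e_{-1},w,c)$ specialize to subgroups of finite index in the integral
points of the unipotent radicals of two opposite parabolic $k$-subgroups. In $k$-rank at least two,
such a pair of subgroups generates a subgroup of finite index in $\mathbf G(O_k)$. This is a theorem
of Raghunathan and Venkataramana, see \cite[Section 2]{Ve1}. So the monodromy group is arithmetic.

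\subsection{Property (T)}
We use two theorems of Ershov, Jaikin-Zapirain and Kassabov \cite[Theorems 1.1 and 1.2]{EJK}. The
first implies that the elementary group ${\rm EL}_3(R)$ has property (T). The second concerns a group
generated by subgroups $X_\beta$, indexed by an irreducible root system of rank at least two, which
satisfy two conditions.
\begin{itemize}
\item[(i)] If $\beta'$ is not a negative multiple of $\beta$, then $[X_\beta,X_{\beta'}]$ lies in the group
generated by the $X_{i\beta+j\beta'}$ with $i,j\ge1$.
\item[(ii)] For every system of positive roots and every positive $\beta$ which is not a multiple of a
simple root, $X_\beta$ lies in the group generated by the $X_{\beta'}$ with $\beta'$ positive and not
proportional to $\beta$.
\end{itemize}
The conclusion is that $\bigcup X_\beta$ is a Kazhdan subset.

We take the root system $BC_3$, with basis $\epsilon_1,\epsilon_2,\epsilon_3$ and $\epsilon_{-j}=-\epsilon_j$. Put
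$M_2=(H_1\oplus H_2\oplus H_3)^\perp$ and
$$X_{\epsilon_j+\epsilon_k}=\{E(e_j,be_k,0)\},\quad X_{\epsilon_j}=\{E(e_j,w,c)\mid w\in M_2\},\quad
X_{2\epsilon_j}=\{E(e_j,0,c)\}.$$
These groups generate all $E(e_{\pm1},w,c)$. The latter move $e_1$ to any $e_j$ by elementary
operations, so they generate $G=\EU(M)$. Condition (i) follows from (\ref{E1})--(\ref{E4}). For (ii) we
may assume by symmetry that the simple roots are $\epsilon_1-\epsilon_2,\ \epsilon_2-\epsilon_3,\ \epsilon_3$. We have
$X_{\epsilon_1-\epsilon_3}=[X_{\epsilon_1-\epsilon_2},X_{\epsilon_2-\epsilon_3}]$. Since $M_2$ contains $H_4$, we have
$X_{\epsilon_j+\epsilon_k}=[X_{\epsilon_j},X_{\epsilon_k}]$. For $j=1,2$, Step 1 in the proof of Proposition
\ref{spread} writes each element of $X_{\epsilon_j}\supset X_{2\epsilon_j}$ in terms of $X_{\epsilon_3}$ and
$X_{\epsilon_j\pm\epsilon_3}$. So $\bigcup X_\beta$ is a Kazhdan subset of $\EU(M)$.

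It now suffices to show that the pair $(\EU(M),\bigcup X_\beta)$ has relative property (T). Each
$X_{\epsilon_j+\epsilon_k}$ lies in a copy of ${\rm EL}_3(R)$ inside $\EU(M)$, so it has relative property (T).
Fix finitely many generators $w_\nu$ of $M_2$, and for each of them one transformation
$E(e_k,w_\nu,c_\nu)$ for each $k=\pm1,\pm2,\pm3$. Step 1 of Proposition \ref{spread} produces a
transformation $E(e_j,bw_\nu,c)$, for any $b\in R$, as a word of bounded length in these fixed elements
and the groups $X_{\epsilon_i+\epsilon_k}$. As in the proof of Proposition \ref{start}, each $E(e_j,0,c)$ is a
single commutator of elements of those groups. So every element of $X_{\epsilon_j}$ is such a word of
bounded length. Relative property (T) passes to products of bounded length and to finite unions.
This completes the proof of Corollary \ref{cor}.

\begin{thebibliography}{99}
\bibitem{Ad} A.~Adolphson, Hypergeometric functions and rings generated by monomials, Duke Math. J. 73 (1994).
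\bibitem{AGV} V.~I.~Arnold, S.~M.~Gusein-Zade, A.~N.~Varchenko, Singularities of differentiable maps II, Birkh\"auser, 1988.
\bibitem{AHN} G.~Averkov, J.~Hofscheier, B.~Nill, Generalized flatness constants, spanning lattice polytopes, and the Gromov width, arXiv:1911.03511.
\bibitem{Bea} A.~Beauville, Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes, Lecture Notes in Math. 1194, Springer, 1986.
\bibitem{Be1} F.~Beukers, Irreducibility of A-hypergeometric systems, Indag. Math. 21 (2011).
\bibitem{Be2} F.~Beukers, Monodromy of A-hypergeometric functions, J. reine angew. Math. 718 (2016); arXiv:1101.0493.
\bibitem{BH} F.~Beukers, G.~Heckman, Monodromy for the hypergeometric function ${}_nF_{n-1}$, Invent. Math. 95 (1989).
\bibitem{BT} C.~Brav, H.~Thomas, Thin monodromy in Sp(4), Compositio Math. 150 (2014).
\bibitem{DM} P.~Deligne, G.~D.~Mostow, Monodromy of hypergeometric functions and non-lattice integral monodromy, Publ. Math. IHES 63 (1986).
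\bibitem{Eb} W.~Ebeling, An arithmetic characterisation of the symmetric monodromy groups of singularities, Invent. Math. 77 (1984).
\bibitem{EJK} M.~Ershov, A.~Jaikin-Zapirain, M.~Kassabov, Property (T) for groups graded by root systems, Mem. Amer. Math. Soc. 249 (2017); arXiv:1102.0031.
\bibitem{FM} J.~Forsg{\aa}rd, L.~F.~Matusevich, A Zariski theorem for monodromy of A-hypergeometric systems, arXiv:2005.00275.
\bibitem{FMS} E.~Fuchs, C.~Meiri, P.~Sarnak, Hyperbolic monodromy groups for the hypergeometric equation and Cartan involutions, J. Eur. Math. Soc. 16 (2014).
\bibitem{GKZ1} I.~M.~Gel'fand, M.~M.~Kapranov, A.~V.~Zelevinsky, Hypergeometric functions and toral manifolds, Funct. Anal. Appl. 23 (1989).
\bibitem{GKZ2} I.~M.~Gel'fand, M.~M.~Kapranov, A.~V.~Zelevinsky, Generalized Euler integrals and A-hypergeometric functions, Adv. Math. 84 (1990).
\bibitem{GKZ3} I.~M.~Gel'fand, M.~M.~Kapranov, A.~V.~Zelevinsky, Discriminants, resultants, and multidimensional determinants, Birkh\"auser, 1994.
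\bibitem{Gi} A.~B.~Givental, Twisted Picard-Lefschetz formulas, Funct. Anal. Appl. 22 (1988).
\bibitem{GM} Y.~Goto, S.-J.~Matsubara-Heo, Homology and cohomology intersection numbers of GKZ systems, arXiv:2006.07848.
\bibitem{Ja} W.~A.~M.~Janssen, Skew-symmetric vanishing lattices and their monodromy groups, Math. Ann. 266 (1983).
\bibitem{Kh} A.~G.~Khovanskii, Newton polyhedra and toroidal varieties, Funct. Anal. Appl. 11 (1977).
\bibitem{Ko} A.~G.~Kouchnirenko, Poly\`edres de Newton et nombres de Milnor, Invent. Math. 32 (1976).
\bibitem{MKV} B.~A.~Magurn, W.~van der Kallen, L.~N.~Vaserstein, Absolute stable rank and Witt cancellation for noncommutative rings, Invent. Math. 91 (1988).
\bibitem{No} M.~V.~Nori, Zariski's conjecture and related problems, Ann. Sci. \'Ecole Norm. Sup. 16 (1983).
\bibitem{SW} M.~Schulze, U.~Walther, Resonance equals reducibility for A-hypergeometric systems, Algebra Number Theory 6 (2012).
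\bibitem{SV} S.~Singh, T.~N.~Venkataramana, Arithmeticity of certain symplectic hypergeometric groups, Duke Math. J. 163 (2014).
\bibitem{SVdB} \v{S}.~\v{S}penko, M.~Van den Bergh, Perverse schobers and GKZ systems, Adv. Math. 402 (2022).
\bibitem{Ve1} T.~N.~Venkataramana, Image of the Burau representation at $d$-th roots of unity, Ann. of Math. 179 (2014).
\bibitem{Ve2} T.~N.~Venkataramana, Monodromy of cyclic coverings of the projective line, Invent. Math. 197 (2014).
\bibitem{Vs} C.~Verschoor, On the monodromy invariant Hermitian form for A-hypergeometric systems, arXiv:2011.00707.
\end{thebibliography}

\end{document}
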